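\documentclass[10pt,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,mathptmx,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Unique continuation for isotropic conductivities]{Unique continuation for
isotropic conductivities: the critical exponent is $1/2$
\\
Prolongement unique pour les conductivit\'es isotropes: l'exposant critique
est $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
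\maketitle

{\small
{\bf Abstract.\/}
In dimension $n\ge3$, the equation $\dv(a\nabla u)=0$ has the unique
continuation property for all positive scalar $a$ with modulus of continuity
$\omega$ if and only if $\int_0^1\omega(r)^{-2}\,dr=\infty$. In particular the
property holds for $a\in C^{1/2}$, even in the strong sense, and it fails in
$C^\alpha$ for every $\alpha<1/2$. The counterexamples also give non-uniqueness
in the isotropic Calder\'on problem with local data.
}

{\small
{\bf R\'esum\'e.\/}
En dimension $n\ge3$, l'\'equation $\dv(a\nabla u)=0$ poss\`ede la propri\'et\'e
de prolongement unique pour toute fonction scalaire $a>0$ de module de
continuit\'e $\omega$ si et seulement si $\int_0^1\omega(r)^{-2}\,dr=\infty$.
Cette propri\'et\'e est donc vraie pour $a\in C^{1/2}$, m\^eme au sens fort, et
fausse dans $C^\alpha$ pour tout $\alpha<1/2$. On en d\'eduit la non-unicit\'e
dans le probl\`eme de Calder\'on isotrope \`a donn\'ees locales.
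}

\section{Introduction}

Let $A(x)$ be a real, symmetric, positive definite matrix on a connected open
set $\Omega\subset\R^n$. The equation
\begin{equation}
  \dv(A\nabla u)=0
  \label{A-eq}
\end{equation}
has the \emph{unique continuation property} if a solution $u\in H^1_\loc(\Omega)$
that vanishes on a non-empty open set must vanish identically. It has the
\emph{strong} property if it is enough that $u$ vanishes to infinite order at
one point $x_0$, that is, $\int_{|x-x_0|<r}u^2\,dx=O(r^N)$ for all $N$.

The strong property holds when $A$ is Lipschitz \cite{AKS,GL}, and for $n=2$ no
continuity is needed \cite{Al}. For $n\ge3$, Pli\'s \cite{Pli} found H\"older
continuous counterexamples in non-divergence form, and Miller \cite{Mil} did so
for \eqref{A-eq}. Mandache \cite{Man} obtained them for every modulus of
continuity $\omega$ with $\int_0^1\omega(r)^{-1}\,dr<\infty$.

All these examples are anisotropic. For the conductivity equation
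\begin{equation}
  \dv(a\nabla u)=0,\qquad a\colon\Omega\to\,]0,\infty[\,,
  \label{a-eq}
\end{equation}
the question of the necessary regularity goes back to Miller. Jeznach
\cite{Jez} showed that this case is different, by proving unique continuation
for $a\in C^\alpha$ with $\alpha>2/3$. That left the range $\alpha\le2/3$ open,
and we know of no earlier counterexample with a continuous scalar coefficient.

The first theorem gives the exact condition. A \emph{modulus} is here a
continuous, non-decreasing, concave function $\omega$ on $[0,\infty[$ that
vanishes only at $0$. We write $a\in C^\omega$ if
$|a(x)-a(y)|\le C\omega(|x-y|)$, and $B_r=\{|x|<r\}$.

\begin{theorem}
  \label{main-thm}
Let $n\ge3$ and let $\omega$ be a modulus. If
\begin{equation}
  \int_0^1\frac{dr}{\omega(r)^2}=\infty,
  \label{O-cnd}
\end{equation}
then \eqref{a-eq} has the unique continuation property for every positive
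$a\in C^\omega_\loc(\Omega)$.

If the integral is finite, there exist $a\in C^\omega(\overline B_1)$ with
$\frac12\le a\le2$ and $u\in C^1(\overline B_1)$ such that \eqref{a-eq} holds in
$B_1$ and $\supp u=\overline B_1\cap\{x_n\le0\}$.
\end{theorem}

In the H\"older scale, unique continuation therefore holds precisely for
$\alpha\ge1/2$. If $\omega(r)=r^{1/2}|\log r|^\beta$ near $0$, it holds precisely
for $\beta\le1/2$.

The second half of the theorem has a consequence for inverse problems. Let
$\Omega$ be a ball and let $\Gamma\subset\partial\Omega$ be open. The local
Dirichlet-to-Neumann map $\Lambda_a^\Gamma$ sends $f\in H^{1/2}(\partial\Omega)$,
supported in $\Gamma$, to the conormal derivative on $\Gamma$ of the solution of
\eqref{a-eq} with trace $f$.

\begin{corollary}
  \label{DN-cor}
Let $n\ge3$, suppose that \eqref{O-cnd} fails, and let
$\overline\Gamma\ne\partial\Omega$. Then infinitely many positive scalar
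conductivities $a\in C^\omega(\overline\Omega)$ have one and the same map
$\Lambda_a^\Gamma$. They can be chosen to coincide near $\overline\Gamma$.
\end{corollary}

The uniqueness result extends to matrices. A scalar factor then needs only half
the regularity of the rest of the matrix.

\begin{theorem}
  \label{matrix-thm}
Let $\omega$ be a modulus satisfying \eqref{O-cnd}, and let
$0<a\in C^\omega_\loc(\Omega)$. Suppose either that $G=I$, or that $\omega^2$ is
a modulus and $G\in C^{\omega^2}_\loc(\Omega)$ is symmetric and positive
definite. Then, for locally bounded real $V$ and $W$, the equation
\begin{equation}
  \dv(aG\nabla u)=W\cdot\nabla u+Vu
  \label{aG-eq}
\end{equation}
has the unique continuation property. It has the strong property if, for some
$\theta\in\,]0,1]$, also
\begin{equation}
  \omega(sr)\le Cs^\theta\omega(r)\quad\text{for}\quad 0<s,r\le1.
  \label{type-cnd}
\end{equation}
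\end{theorem}

For example, the strong property holds for $a\in C^{1/2}$ and Lipschitz $G$. The
case $G=I$ contains the first half of Theorem~\ref{main-thm}.

The proofs loosely resemble the scheme that Johnsen \cite{Joh} used for operators of type
$1,1$. There a symbol is split according to how its frequency compares with that
of the function, the pieces are estimated pointwise, and their spectra are found
from a support rule. The obstruction lies on the twisted diagonal, and sharpness
comes from Ching's sums of resonant blocks \cite{Chi}.

Here the splitting is made at the slope $\tau$ of a Carleman weight. The
low-frequency part of $a$ is scalar, so it can be divided out. This and the
high-frequency part each cost a factor $\tau\omega(1/\tau)$, while the weight
gains $\sqrt{\tau'}$. One is led to $\tau'\sim\tau^2\omega(1/\tau)^2$, and
\eqref{O-cnd} says that $\tau$ does not blow up.

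Conversely, a harmonic wave of horizontal frequency $\eta$ decays like
$e^{-|\eta|t}$. A frequency $\xi$ of the coefficient moves
it to $\xi+\eta$. So the set $|\xi+\eta|=|\eta|$ is an analogue of the twisted
diagonal. Placing the spectrum of $a$ on this set gives the following block, from
which the counterexamples are assembled.

\begin{proposition}[the resonant block]
  \label{block-prop}
There are $\eps_0,C>0$ with the following property. For $0<\eps\le\eps_0$ there
exist smooth real functions $a$, $u$, $V$ of $(x,y,t)\in\R^2\times[0,1/\eps]$
such that $\dv(a\nabla u)=Vu$ and
\begin{equation}
  |a-1|+|\nabla a|\le C\eps,\qquad |V|\le C\eps^6,\qquad
  0<|u|+|\nabla u|\le Ce^{-t}.
  \label{block-ineq}
\end{equation}
For $t$ near either endpoint one has $a=1$ and $V=0$, and
\begin{equation}
  u=e^{-t}\cos x\quad\text{near } t=0,\qquad
  u=e^{-(1+\eps)t}\cos((1+\eps)y)\quad\text{near } t=1/\eps.
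  \label{ends-eq}
\end{equation}
\end{proposition}

\section{On the proofs}

The coordinates $x=e^{-t}\vartheta$ identify $B_1\setminus\{0\}$, equipped with
the metric $|x|^{-2}dx^2$, with the half-cylinder $M=\,]0,\infty[\,\times S^{n-1}$.
Let $D$ denote the gradient and the covariant derivative on $M$, $\Div$ the
divergence and $dm$ the volume. The unit field $\ee=\partial_t$ is parallel.
Matrices are regarded as endomorphisms of the tangent spaces. Put
\[
  \nu=\tfrac{n-2}2,\qquad d\mu=e^{-2\nu t}\,dm,\qquad
  \Div_\mu F=\Div F-2\nu\ip{\ee}{F}.
\]
Then $|Du|=|x||\nabla u|$ and $\Div_\mu(ADu)=|x|^2\dv(A\nabla u)$. The
Christoffel symbols are $O(1/|x|)$ and $DI=0$, so
\begin{equation}
  |DA|\le C\bigl(|x||\nabla A|+|A-I|\bigr).
  \label{DA-ineq}
\end{equation}

A weight is a function $h\in C^2([0,\infty[)$ for which $h''$ is positive and
locally Lipschitz. We write
\[
  \tau=h',\qquad \kappa=h'',\qquad
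  \|f\|_h^2=\int_M e^{2h}|f|^2\,d\mu,\qquad \E(w)=|Dw|+\tau|w|.
\]

\begin{lemma}
  \label{C-lem}
For $\lambda\ge1$ there are $\delta\in\,]0,\frac12]$ and $C>0$, depending only on
$n$ and $\lambda$, such that the following holds. Let $Q$ be a locally Lipschitz
field of symmetric endomorphisms on $M$ with $\lambda^{-1}\le Q\le\lambda$, and
suppose that almost everywhere
\begin{equation}
  \tau\ge1/\delta,\qquad \kappa\le\delta\tau^2,\qquad
  |\kappa'|\le\delta\kappa\tau,\qquad \tau|DQ|\le\delta\kappa.
  \label{h-cnd}
\end{equation}
Let $w\in H^1$ and $F_0,F\in L^2$ have compact supports in $\{t\ge2\}$, and let
$\Div_\mu(QDw)=F_0+\Div_\mu F$. Then
\begin{equation}
  \bigl\|\sqrt\kappa\,\E(w)\bigr\|_h\le C\bigl\||F_0|+\tau|F|\bigr\|_h.
  \label{C-ineq}
\end{equation}
\end{lemma}

\begin{proof}
Put $Pw=\Div_\mu(QDw)$. We first show that
\begin{equation}
  \bigl\|\sqrt\kappa\,\E(w)\bigr\|_h\le C\|Pw\|_h
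  \label{L2-ineq}
\end{equation}
for all $w\in H^2$ with compact support in $M$. Let $v=e^{h-\nu t}w$, $N=Q\ee$
and $\gamma=\ip{Q\ee}{\ee}$, and write $Nv=\ip{N}{Dv}$. A direct computation
gives
\begin{equation}
  e^{h-\nu t}Pw=Sv-Tv+\bigl(\kappa\gamma-(\tau-\nu)\Div N\bigr)v,
  \label{conj-eq}
\end{equation}
where
\[
  Sv=\Div(QDv)+(\tau^2-\nu^2)\gamma v,\qquad Tv=2\tau Nv+2\kappa\gamma v.
\]
By \eqref{h-cnd}, the last term in \eqref{conj-eq} is
$O(\kappa|v|)=O(\sqrt{\delta\kappa}\,\tau|v|)$.

The following integrals are taken with respect to $dm$. For $Z=\tau N$, Rellich's
identity reads
\[
  -2\int\Div(QDv)\,Zv
  =\int 2\ip{D_{QDv}Z}{Dv}-(\Div Z)\ip{QDv}{Dv}-\ip{(D_ZQ)Dv}{Dv}.
\]
Here $D_XZ=\kappa\ip{X}{\ee}N+\tau(D_XQ)\ee$. Moreover, \eqref{h-cnd} gives
$\tau|DQ|\le\delta\kappa$ and $|D(\kappa\gamma)|\le C\delta\kappa\tau$. With two
further integrations by parts we obtain
\begin{align*}
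  -\int\Div(QDv)\,2\tau Nv
   &=\int 2\kappa(Nv)^2-\kappa\gamma\ip{QDv}{Dv}+O(\delta\kappa|Dv|^2),\\
  -\int(\tau^2-\nu^2)\gamma v\,2\tau Nv
   &=\int(3\tau^2-\nu^2)\kappa\gamma^2v^2+O(\delta\kappa\tau^2v^2),\\
  -\int Sv\,2\kappa\gamma v
   &=\int2\kappa\gamma\ip{QDv}{Dv}-2(\tau^2-\nu^2)\kappa\gamma^2v^2
      +O(\delta\kappa\tau|v||Dv|).
\end{align*}
Adding these, we get for small $\delta$
\[
  \tfrac12\int|Sv-Tv|^2\ge-\int Sv\,Tv
  \ge\int\kappa\gamma\ip{QDv}{Dv}+\kappa\gamma^2\tau^2v^2-C\delta\kappa\,\E(v)^2
  \ge c\int\kappa\,\E(v)^2.
\]
The last term of \eqref{conj-eq} can now be absorbed. Since
$e^{h-\nu t}\E(w)\le C\E(v)$, this proves \eqref{L2-ineq}.

For \eqref{C-ineq}, let the supports lie in $\{2\le t\le R\}$. Let
$z\in H^1_0(\{0<t<R+2\})$ solve the coercive equation
\[
  Pz-K\tau^2z=\Div_\mu F.
\]
Test this equation with $e^{2h}\tau^2z$, and note that
$|(e^{2h}\tau^2)'|\le4e^{2h}\tau^3$. If $K$ is large in terms of $\lambda$, the
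result is
\begin{equation}
  \|\tau\,\E(z)\|_h\le C\|\tau F\|_h.
  \label{z-ineq}
\end{equation}
Choose $\zeta(t)$ supported in $[1,R+1]$ and equal to $1$ near $[2,R]$, with two
derivatives bounded independently of $R$. Then
\[
  P(w-\zeta z)=F_0-K\tau^2\zeta z-2\zeta'Nz-(P\zeta)z.
\]
Since $|P\zeta|\le C(1+|DQ|)\le C\tau$, the right-hand side is bounded by
$|F_0|+C\tau\E(z)$. It is thus in $L^2$, and $Q$ is locally Lipschitz, so
$w-\zeta z\in H^2$ by interior regularity \cite[Thm.~8.8]{GT}. Apply
\eqref{L2-ineq} to $w-\zeta z$. Then \eqref{C-ineq} follows from \eqref{z-ineq}
and $\sqrt\kappa\le\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{matrix-thm}]
Suppose either that $u=0$ near $x_0$, or that \eqref{type-cnd} holds and $u$
vanishes to infinite order at $x_0$. In the first case put $\theta=0$, so that
\eqref{type-cnd} is trivially true. After an affine change of variables we may
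assume $x_0=0$, $G(0)=I$ and $\overline B_2\subset\Omega$.

It suffices to show that $u=0$ in $B_{e^{-4}}$. Indeed, in the original variables
this set contains a ball around $x_0$ whose radius is bounded below for $x_0$ in
compact subsets of $\Omega$. The interior of $\{u=0\}$ is then non-empty and
closed in $\Omega$. Below, $C$ is independent of the parameters $L$, $\tau_0$ and
$R$.

\emph{The weight.} For $L,\tau_0\ge1$ define $\tau(t)$, $t\ge0$, by
\[
  \int_{1/\tau(t)}^{1/\tau_0}\frac{dr}{\omega(r)^2}=L^2\int_0^te^{-2\theta s}\,ds.
\]
This is possible by \eqref{O-cnd}. The function $\tau$ is increasing, and it is
bounded if $\theta>0$. With $h=\int_0^t\tau$ we have
\begin{equation}
  \sqrt\kappa=L\tau\sigma,\qquad\text{where}\quad
  \sigma=e^{-\theta t}\omega(1/\tau).
  \label{kappa-eq}
\end{equation}
By concavity, $\tau\omega(1/\tau)$ is a non-decreasing function of $\tau$, while
$\omega(1/\tau)$ is non-increasing. Hence
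\begin{equation}
  \tau\sigma\ge\omega(1)e^{-t},\qquad
  \frac{\kappa}{\tau^2}\le L^2\omega(1/\tau_0)^2,\qquad
  \frac{|\kappa'|}{\kappa\tau}\le\frac2{\tau}+\frac{2\kappa}{\tau^2}.
  \label{w-ineq}
\end{equation}
So the first three conditions in \eqref{h-cnd} hold once $\tau_0$ is large in
terms of $L$, which we assume.

\emph{The splitting.} Put $\rho(x)=|x|/\tau$. Then
$|\nabla\rho|=\tau^{-1}+\kappa\tau^{-2}\le1$, and $\omega(\rho)\le C\sigma$ by
\eqref{type-cnd}. Take $0\le\phi\in C_0^\infty(B_1)$ with integral $1$, and define
\[
  \tilde a(x)=\int a(x-\rho(x)y)\phi(y)\,dy,\qquad
  Q(x)=\int G(x-\rho(x)y)\phi(y)\,dy.
\]
These inherit the upper and lower bounds of $a$ and $G$. The mollification of $a$
at scale $\rho$ has derivatives $O(\omega(\rho)/\rho)$ in both $x$ and $\rho$, and
similarly for $G$ with $\omega^2$. This gives the pointwise estimates
\begin{equation}
  |a-\tilde a|\le C\sigma,\qquad |D\tilde a|\le C\tau\sigma,\qquad
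  |G-Q|\le C\sigma^2,\qquad |DQ|\le C\tau\sigma^2.
  \label{split-ineq}
\end{equation}
The last one is trivial for $G=I$. Otherwise it follows from \eqref{DA-ineq},
because the concavity of $\omega^2$ gives
$|Q-I|\le C\omega(2\tau\rho)^2\le C\tau\omega(\rho)^2$. In particular
$\tau|DQ|\le CL^{-2}\kappa$, so all of \eqref{h-cnd} holds for large $L$.

Let $\chi(t)$ be supported in $[2,R+1]$ and equal to $1$ on $[3,R]$, with $\chi'$
bounded independently of $R$. Put $w=\chi u$, and let $\Sigma$ be the set where
$t\in[2,3]\cup[R,R+1]$. The field $J=\chi aGDu$ satisfies, by \eqref{aG-eq},
\[
  |J-aGDw|\le C1_\Sigma|u|,\qquad
  |\Div_\mu J|\le Ce^{-t}\E(w)+C1_\Sigma\E(u).
\]
Dividing $J$ by $\tilde a$, we find $\Div_\mu(QDw)=F_0+\Div_\mu F$ with
\[
  F_0=\frac{\Div_\mu J}{\tilde a}-\frac{\ip{J}{D\tilde a}}{\tilde a^2},\qquad
  F=QDw-\frac J{\tilde a}.
\]
By \eqref{split-ineq}, \eqref{w-ineq} and \eqref{kappa-eq},
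\[
  |F_0|+\tau|F|\le C\tau\sigma\,\E(w)+C1_\Sigma\E(u)
  =\frac CL\sqrt\kappa\,\E(w)+C1_\Sigma\E(u).
\]
Fix $L$ so large that the first term is absorbed in \eqref{C-ineq}. Then
\begin{equation}
  \bigl\|\sqrt\kappa\,\E(w)\bigr\|_h\le C\|1_\Sigma\E(u)\|_h.
  \label{fin-ineq}
\end{equation}

\emph{Conclusion.} The contribution of $\{R\le t\le R+1\}$ to the right-hand side
tends to $0$ as $R\to\infty$. This is clear if $u=0$ near the origin. In the
other case $\tau$ is bounded, so $e^h$ is at most a power of $1/|x|$, while $u$
and, by Caccioppoli's inequality, $\nabla u$ vanish to infinite order.

Since $h$ and $\tau$ increase and $\sqrt\kappa\ge\omega(1)e^{-t}$, we obtain from
\eqref{fin-ineq}
\[
  e^{h(4)}\tau(4)\,\|e^{-t}u\|_{L^2(\{t>4\},\mu)}
  \le Ce^{h(3)}\tau(3)\,\|u\|_{H^1(\{2<t<3\})}.
\]
As $h(4)-h(3)\ge\tau_0$, letting $\tau_0\to\infty$ gives $u=0$ for $t>4$.
\end{proof}

We turn to the counterexamples. From now on $(x,y,t)$ are Cartesian coordinates
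in $\R^3$.

\begin{proof}[Proof of Proposition~\ref{block-prop}]
Put $X=x$, $Y=(1+\eps)y$ and $T=\eps t\in[0,1]$. Let $\nabla'$ and $\Delta'$ act
in $(X,Y)$. For $u_*=e^{-t}U(X,Y,T)$, the residual
$\mathcal R=e^t\dv(a\nabla u_*)$ is
\begin{equation}
  \mathcal R=(\eps\partial_T-1)\bigl(a(\eps\partial_T-1)U\bigr)
   +\partial_X(a\partial_XU)+(1+\eps)^2\partial_Y(a\partial_YU).
  \label{R-eq}
\end{equation}
Let $\mathcal T$ be the algebra of finite sums $\sum c_{ij}(T)\cos iX\cos jY$
with $c_{ij}\in C^\infty([0,1])$. We take
\[
  U=\sum_{m=0}^{11}\eps^mU_m,\qquad a=1+\sum_{m=1}^{11}\eps^mb_m,
\]
with $U_m,b_m\in\mathcal T$ independent of $\eps$. Then $\mathcal R$ is a
polynomial in $\eps$ with coefficients in $\mathcal T$.

\emph{The leading term.} Choose a smooth $\beta\colon[0,1]\to[0,1]$, equal to $0$
near $0$ and to $1$ near $1$, such that $2\beta-1$ has exactly one zero and this
zero is simple. Set
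\[
  U_0=f\cos X+g\cos Y,\qquad f=e^{-T\beta}(1-\beta),\qquad g=e^{-T\beta}\beta.
\]
The constant term of $\mathcal R$ is $(\Delta'+1)U_0=0$. Near $T=0$ and $T=1$,
the function $e^{-t}U_0$ is the harmonic function prescribed in \eqref{ends-eq}.

\emph{The correctors.} For $1\le m\le11$, the coefficient of $\eps^m$ in
\eqref{R-eq} vanishes if and only if
\begin{equation}
  (\Delta'+1)U_m+\nabla'b_m\cdot\nabla'U_0=R_m,
  \label{Um-eq}
\end{equation}
where $R_m\in\mathcal T$ is determined by the $U_l$ and $b_l$ with $l<m$. The
operator $\Delta'+1$ multiplies $\cos iX\cos jY$ by $1-i^2-j^2$. So the only
obstructions to solving for $U_m$ are the components along $\cos X$ and $\cos Y$.

A frequency of $b_m$ contributes to these components only if it is a difference
of two of the points $(\pm1,0)$, $(0,\pm1)$. Accordingly, for a symmetric
$2\times2$ matrix $H(T)$ we let
\[
  b_m=H_{11}\cos2X+2H_{12}\cos X\cos Y+H_{22}\cos2Y.
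\]
Then
\begin{align*}
  \nabla'b_m\cdot\nabla'U_0
  ={}&(H_{11}f+H_{12}g)\cos X+(H_{12}f+H_{22}g)\cos Y\\
  &-H_{11}f\cos3X-H_{22}g\cos3Y-H_{12}(f\cos2X\cos Y+g\cos X\cos2Y).
\end{align*}
Let $q=(f,g)^{\mathsf T}$, which never vanishes. Let $d(T)\in\R^2$ consist of the
coefficients of $\cos X$ and $\cos Y$ in $R_m$. The symmetric matrix
\[
  H=\frac{dq^{\mathsf T}+qd^{\mathsf T}}{|q|^2}
    -\frac{(d\cdot q)\,qq^{\mathsf T}}{|q|^4}
\]
is smooth in $T$ and satisfies $Hq=d$. With this choice, \eqref{Um-eq} has a
unique solution $U_m\in\mathcal T$ without components along $\cos X$ and $\cos Y$.

Near $T=0$ and $T=1$, the pair $a=1$, $U=U_0$ gives $\mathcal R=0$ for every
$\eps$. By induction $R_m$, $b_m$ and $U_m$ vanish there. Hence
$\mathcal R=O(\eps^{12})$ with all its derivatives, $\mathcal R=0$ near the
endpoints, and $|a-1|+|\nabla a|\le C\eps$.

\emph{The nodal set.} It remains to make the residual divisible by the solution.
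Suppose $U_0=0$ and $\nabla'U_0=0$ at some point. Then $f=g>0$ and
$\cos X=-\cos Y=\pm1$ there, so $\partial_TU_0=\pm(f-g)'\ne0$. By periodicity and
compactness, $|U|+|\nabla'U|+|\partial_TU|\ge c>0$ for small $\eps$. Therefore
\begin{equation}
  e^{2t}\bigl(u_*^2+|\nabla u_*|^2\bigr)
  =U^2+(\partial_XU)^2+(1+\eps)^2(\partial_YU)^2+(\eps\partial_TU-U)^2
  \ge c\eps^2.
  \label{nodal-ineq}
\end{equation}
The expression in the middle has uniformly bounded derivatives. With
$E=\dv(a\nabla u_*)=e^{-t}\mathcal R$, define
\[
  p=\frac{E}{2a\bigl(u_*^2+|\nabla u_*|^2\bigr)},\qquad u=u_*(1-pu_*).
\]
By \eqref{nodal-ineq}, $p$ and its derivatives of order at most $2$ are
$O(e^t\eps^{12-6})$. Since $E-2ap|\nabla u_*|^2=2apu_*^2$, we get
\[
  \dv(a\nabla u)
  =u_*\bigl(2apu_*-u_*\dv(a\nabla p)-4a\nabla p\cdot\nabla u_*-2pE\bigr).
\]
The bracket is $O(\eps^6)$, and so is $pu_*$. Let $V$ be the bracket divided by
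$1-pu_*$. Then $\dv(a\nabla u)=Vu$, and both $p$ and $V$ vanish near the
endpoints. At a zero of $u$ one has $u_*=0$ and $\nabla u=\nabla u_*\ne0$. So
\eqref{block-ineq} and \eqref{ends-eq} hold.
\end{proof}

The bounded potential will be removed by the following identity. Suppose that
$w\in H^1$ and $0<\psi\in C^1$ satisfy $\dv(a\nabla w)=Vw$ and
$\dv(a\nabla\psi)=V\psi$. Then
\begin{equation}
  \dv\bigl(a\psi^2\nabla(w/\psi)\bigr)
  =\dv(\psi a\nabla w-wa\nabla\psi)=0.
  \label{gauge-eq}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main-thm}]
Only the second half remains. It is enough to treat $n=3$, since all functions
can be taken independent of any further variables. Replacing $\omega(r)$ by
$\min(\omega(r),r^{1/3})$ keeps the integral finite and makes $C^\omega$ smaller.
So we may assume $\omega(r)\le r^{1/3}$.

\emph{The chain of blocks.} For a large $k_1$ define
\[
  \eps_j=\omega(1/k_j),\qquad k_{j+1}=(1+\eps_j)k_j,\qquad
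  \ell_j=\frac1{k_j\eps_j}.
\]
Then $k_j\to\infty$, because $k_{j+1}-k_j\ge\omega(1)$. Also
$k_j^{-1}-k_{j+1}^{-1}\ge\eps_j/(2k_j)$, whence
\begin{equation}
  \sum_j\ell_j\le2\sum_j\frac{k_j^{-1}-k_{j+1}^{-1}}{\omega(1/k_j)^2}
  \le2\int_0^1\frac{dr}{\omega(r)^2}<\infty.
  \label{length-ineq}
\end{equation}
Put $t_j=-\sum_{i\ge j}\ell_i$, $c_1=1$ and $c_{j+1}=c_je^{-1-1/\eps_j}$. Let
$a_j$, $u_j$, $V_j$ be given by Proposition~\ref{block-prop} for $\eps=\eps_j$,
with $x$ and $y$ interchanged when $j$ is even. On the slab $t_j\le t\le t_{j+1}$
set
\[
  a=a_j(z_j),\qquad u=c_ju_j(z_j),\qquad V=k_j^2V_j(z_j),\qquad
  z_j=k_j(x,y,t-t_j).
\]
For $t\ge0$ set $a=1$ and $u=V=0$.

By \eqref{ends-eq} the pieces fit together smoothly for $t_1<t<0$. We have
$|V|\le Ck_j^2\eps_j^6\le C$. Moreover $c_{j+1}\le\exp(-k_j^{1/3})$, so
$|u|+|\nabla u|\le Ck_jc_j\to0$. Thus $u$ is $C^1$, and $\dv(a\nabla u)=Vu$ holds
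weakly across $t=0$ as well. By \eqref{block-ineq} the zeros of $u$ are nowhere
dense in $\{t<0\}$. For large $k_1$ we also have $|a-1|\le\frac14$.

If $z$ and $z'$ lie in the $j$th slab, the concavity of $\omega$ gives
\[
  |a(z)-a(z')|\le C\omega(1/k_j)\min(1,k_j|z-z'|)\le C\omega(|z-z'|).
\]
Since $a=1$ on the faces of all slabs and for $t\ge0$, the same bound holds, with
$2C$, for arbitrary $z$ and $z'$. Hence $a\in C^\omega$.

\emph{Removing the potential.} Replace $a$, $u$, $V$ by $a(rz)$, $u(rz)$,
$r^2V(rz)$, for $z\in B_2$ and small $r>0$. Then $a$ is bounded in $C^{1/3}$
uniformly in $r$, and $\|V\|_\infty\le Cr^2$. By the Lax--Milgram lemma there is
$\varphi\in H^1_0(B_2)$ with
\[
  \dv(a\nabla\varphi)-V\varphi=V,\qquad \|\varphi\|_{H^1}\le Cr^2.
\]
The interior estimates for divergence form equations with H\"older continuous
leading coefficients and bounded data \cite[\S\S8.6, 8.11]{GT} give
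\[
  \|\varphi\|_{C^{1,1/3}(\overline B_1)}
  \le C\bigl(\|\varphi\|_{L^2(B_2)}+\|V\|_\infty\bigr)\le Cr^2.
\]
So $\psi=1+\varphi$ solves $\dv(a\nabla\psi)=V\psi$ and is close to $1$ in
$C^1(\overline B_1)$. By \eqref{gauge-eq}, the conductivity $a\psi^2$ and the
solution $u/\psi$ have all the required properties.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{DN-cor}]
After a rigid motion and a dilation we may assume that $\Omega\subset B_1$, that
$\overline\Gamma\subset\{x_n>0\}$, and that $\Omega$ meets $\{x_n<0\}$. Take $a$
and $u$ from Theorem~\ref{main-thm}. For small $s$ put $\psi_s=1+su$ and
$a_s=a\psi_s^2$. The $a_s$ are distinct positive elements of
$C^\omega(\overline\Omega)$, and they equal $a$ for $x_n\ge0$.

Let $w$ solve \eqref{a-eq} in $\Omega$ with trace $f$ supported in $\Gamma$. By
\eqref{gauge-eq} with $V=0$, the function $w/\psi_s$ solves the equation for
$a_s$. Since $\psi_s=1$ near $\overline\Gamma$, it has the same trace $f$ and the
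same conormal derivative on $\Gamma$. Hence
$\Lambda_{a_s}^\Gamma=\Lambda_a^\Gamma$.
\end{proof}

\begin{remark}
The closest earlier work known to us is that of Jeznach \cite{Jez}. Besides the
scalar result for $\alpha>2/3$, it treats matrices with log-Lipschitz and Osgood
type moduli, so no novelty is claimed for the case $a=1$ of
Theorem~\ref{matrix-thm}. Carleman weights defined by an Osgood equation were used
by Tarama \cite{Tar} and by Del Santo and Prizzi \cite{DP}. Convex weights on the
cylinder are used as in Koch and Tataru \cite{KT}, and Carleman estimates with
right-hand sides in $H^{-1}$ appear in Imanuvilov and Puel \cite{IP}.

Chains of waves with alternating directions are the scheme of
\cite{Pli,Mil,Man}. Small increments of the frequency, driven by an oscillating
potential, occur in Meshkov's example \cite{Mes} and, for real potentials on a
cylinder, in that of Filonov and Krymskii \cite{FK}. The point of
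Proposition~\ref{block-prop} is that a scalar conductivity of amplitude $\eps$
performs such an increment in a slab of thickness $1/\eps$, with no logarithmic
loss; this is why \eqref{length-ineq} matches \eqref{O-cnd} exactly. The passage
from a failure of unique continuation to Corollary~\ref{DN-cor} is the device that
Daud\'e, Kamran and Nicoleau \cite{DKN} used in the anisotropic case.

The account of the literature on unique continuation, in particular of
\cite{Jez}, is given from memory. The proofs do not depend on it: the only quoted
results they use are the interior regularity theorems in \cite{GT}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Al} G.~Alessandrini, Strong unique continuation for general elliptic
equations in 2D, J. Math. Anal. Appl. 386 (2012), 669--676.

\bibitem{AKS} N.~Aronszajn, A.~Krzywicki, J.~Szarski, A unique continuation
theorem for exterior differential forms on Riemannian manifolds, Ark. Mat. 4
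(1962), 417--453.

\bibitem{Chi} C.-H.~Ching, Pseudo-differential operators with nonregular symbols,
J. Differential Equations 11 (1972), 436--447.

\bibitem{DKN} T.~Daud\'e, N.~Kamran, F.~Nicoleau, On nonuniqueness for the
anisotropic Calder\'on problem with partial data, Forum Math. Sigma 8 (2020), e7.

\bibitem{DP} D.~Del Santo, M.~Prizzi, Backward uniqueness for parabolic operators
whose coefficients are non-Lipschitz continuous in time, J. Math. Pures Appl. 84
(2005), 471--491.

\bibitem{FK} N.~Filonov, S.~Krymskii, On the speed of decreasing of solutions to
the Schr\"odinger equation on a half-cylinder, arXiv preprint, 2023.

\bibitem{GL} N.~Garofalo, F.-H.~Lin, Monotonicity properties of variational
integrals, $A_p$ weights and unique continuation, Indiana Univ. Math. J. 35
(1986), 245--268.

\bibitem{GT} D.~Gilbarg, N.~S.~Trudinger, Elliptic partial differential equations
of second order, 2nd ed., Springer, 1983.

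\bibitem{IP} O.~Yu.~Imanuvilov, J.-P.~Puel, Global Carleman estimates for weak
solutions of elliptic nonhomogeneous Dirichlet problems, Int. Math. Res. Not.
(2003), 883--913.

\bibitem{Jez} C.~Jeznach, arXiv preprint on unique continuation for elliptic
equations with non-Lipschitz coefficients, 2025.

\bibitem{Joh} J.~Johnsen, Domains of type $1,1$ operators: a case for
Triebel--Lizorkin spaces, C. R. Acad. Sci. Paris, Ser. I 339 (2004), 115--118.

\bibitem{KT} H.~Koch, D.~Tataru, Carleman estimates and unique continuation for
second-order elliptic equations with nonsmooth coefficients, Comm. Pure Appl.
Math. 54 (2001), 339--360.

\bibitem{Man} N.~Mandache, On a counterexample concerning unique continuation for
elliptic equations in divergence form, Math. Phys. Anal. Geom. 1 (1998),
273--292.

\bibitem{Mes} V.~Z.~Meshkov, On the possible rate of decay at infinity of
solutions of second order partial differential equations, Math. USSR Sb. 72
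(1992), 343--361.

\bibitem{Mil} K.~Miller, Nonunique continuation for uniformly parabolic and
elliptic equations in self-adjoint divergence form with H\"older continuous
coefficients, Arch. Rational Mech. Anal. 54 (1974), 105--117.

\bibitem{Pli} A.~Pli\'s, On non-uniqueness in Cauchy problem for an elliptic
second order differential equation, Bull. Acad. Polon. Sci. 11 (1963), 95--100.

\bibitem{Tar} S.~Tarama, Local uniqueness in the Cauchy problem for second order
elliptic equations with non-Lipschitzian coefficients, Publ. Res. Inst. Math.
Sci. 33 (1997), 167--188.

\end{thebibliography}
\end{document}
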